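# Graph distances converge to the Liouville quantum gravity metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the infinite spanning-tree-weighted planar map, with its graph distance, converges in the local Gromov–Hausdorff–Prokhorov sense to the $\sqrt2$-quantum cone. We prove the corresponding statement for mated-CRT maps for every $\gamma\in(0,2)$. We also prove that Liouville graph distance converges to the Liouville quantum gravity metric. In all three cases the normalization is an exact power.

## 1. Introduction

Fix $\gamma\in(0,2)$. Let $\mu_h$ and $D_h$ be the area measure and metric of $\gamma$-Liouville quantum gravity (LQG). Let $d_\gamma>2$ be the dimension of $D_h$, and put $\xi=\gamma/d_\gamma$ and $Q=2/\gamma+\gamma/2$. We study three models.

- The *Liouville graph distance* $D_h^\delta(u,v)$ is the least number of closed disks, each with interior of $\mu_h$-mass at most $\delta$, needed to cover a path from $u$ to $v$.
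- The *mated-CRT map* is the adjacency graph of unit-mass segments of space-filling SLE on a $\gamma$-quantum cone.
- The *UITM* is the local limit of planar maps weighted by their number of spanning trees. It corresponds to $\gamma=\sqrt2$.

**Previous results.** Ding and Dunlap [DD] proved that Liouville graph distance in a rectangle, divided by its median crossing distance $Q_\delta$, has subsequential limits. By [DZZ, DG20], $Q_\delta=\delta^{-1/d_\gamma+o(1)}$. The metric $D_h$ was constructed from a different approximation, Liouville first passage percolation [DDDF, DFGPS, GM21]. The uniqueness theorem of [GM21] assumes Weyl scaling, which is not known a priori for limits of graph distances. Convergence of such distances is a central open problem; see [GM21, DDG].

Uniform planar maps have metric scaling limits [LG, Mie]. For the UITM and mated-CRT maps, distance exponents are known [GHS19, GHS20, DG20, GP]. For tree-weighted maps, recent work proves convergence of conformal embeddings [A1, A2] and treats directed distances [A3]. To my knowledge, even Gromov–Hausdorff tightness was open for both map models.

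**Theorem A.** *Let $G$ be the UITM with $\gamma=\sqrt2$, or the mated-CRT map with any $\gamma\in(0,2)$. There is $\kappa\in(0,\infty)$ such that*
$$\big(G,\ n^{-1/d_\gamma}\operatorname{dist}_G,\ n^{-1}\#,\ \mathrm{root}\big)\longrightarrow(\mathbb C,\kappa D_h,\mu_h,0)$$
*in law for the local Gromov–Hausdorff–Prokhorov topology. Here $\#$ counts vertices and $h$ is the $\gamma$-quantum cone.*

**Theorem B.** *For every $\gamma\in(0,2)$ there is $\kappa\in(0,\infty)$ such that, for a whole-plane Gaussian free field (GFF) $h$,*
$$\delta^{1/d_\gamma}D_h^\delta\longrightarrow\kappa D_h$$
*locally uniformly in probability. In the setting of [DD, Theorem 1.1], $Q_\delta\sim c\,\delta^{-1/d_\gamma}$, and the normalized distance converges uniformly in probability to a multiple of the internal LQG metric of the rectangle.*

The constants $\kappa$ depend on the model and are not explicit.

**Method.** Both theorems follow from one criterion, Theorem C. There are three main new ingredients.

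1. A first-moment bound on the boxes near a geodesic. It shows that rare local defects barely affect $D_h$ (Sections 4–5).
2. A uniqueness argument that needs no Weyl scaling for the unknown limit (Section 6).
3. A stationary coupling of simple random walk with planar Brownian motion, which makes the UITM an asymptotically local function of LQG (Section 9).

Steering geodesics through shortcuts with bump functions comes from [GM21, DG23], and is in the spirit of Kesten's pattern theorem. Chains of circuits come from [GM20]. The coupling is an intertwining in the spirit of Rogers and Pitman.

## 2. Preliminaries

Write $D=D_h$ and $\mu=\mu_h$. We use the following facts.

**(F1)** [DFGPS, GM21, MQ] $D$ is a proper geodesic metric inducing the Euclidean topology. Lengths in an open set are determined by the field there. Adding a continuous function $f$ multiplies the length element by $e^{\xi f}$ and $\mu$ by $e^{\gamma f}$. Both are covariant under $h\mapsto h(z+r\,\cdot)+Q\log r$. The geodesic between two fixed points is a.s. unique.

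**(F2)** [DFGPS, §3] The diameter of a compact set, measured with paths in a connected neighborhood, has a finite moment of some order greater than $2$. Internal diameters of closed dyadic squares in a bounded set tend to zero uniformly with their side.

**(F3)** [RV], [DD, §6] Masses of disks have finite mean and finite negative moments. Locally uniformly, $\mu(B(z,r))\le r^c$ for small $r$.

For a pseudometric $\mathfrak d$ and an open set $V$, the *wired* pseudometric is
$$\mathfrak d^V(u,v)=\min\{\mathfrak d(u,v),\ \mathfrak d(u,V^c)+\mathfrak d(v,V^c)\}.$$
Multiples $aB$ and $aI$ of balls and squares are concentric.

### Zooming

Let $h$ be a whole-plane GFF with circle average $h_1(0)=0$. Let $g$ be an independent whole-plane GFF modulo the imaginary-geometry period, and put $X=(h,g)$. A *configuration at level $T$*, with law $\mathbf P_T$, consists of $X$ and a Poisson process $\Pi$ of intensity $4e^{\gamma T}\mu$ with i.i.d. labels. Only the map models use $g$, and only the UITM uses $\Pi$.

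For $B=B(z,r)\subset\mathbb D$, let $\mathcal F_B$ be generated by the configuration outside $B$. Put
$$\phi_B(w)=z+rw,\qquad t_B=h_r(z)+Q\log r,\qquad S_B=e^{\xi t_B},$$
$$X^{B,s}=(h\circ\phi_B+Q\log r-s,\ g\circ\phi_B).$$
We regard $X^{B,s}$, together with $\phi_B^{-1}\Pi$, as a configuration at level $T+s$. Its metric is $e^{-\xi s}D\circ\phi_B$. The field $X^B:=X^{B,t_B}$ has the law of $X$.

Given $\mathcal F_B$, the restriction of $X^B$ to $\mathbb D$ is a pair of zero-boundary GFFs plus a harmonic function $H_B$. By Fernique's theorem we can fix $a>0$ such that
$$W_B=\exp\Big(a\sup_{B(0,1/2)}|\nabla H_B|^2\Big)$$
has a finite eighth moment.

A function is *local* if it depends only on the level and on the configuration in $B(0,\rho)$. The constant $\rho\le1/10$ is fixed in the next lemma. In local events, distances are measured with paths in $B(0,\rho)$.

**Lemma 1.** *For small enough $\rho$ the following holds. Let $F\ge0$ be local and let $s$ be $\mathcal F_B$-measurable with $|s-t_B|\le M$. Then*
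$$\mathbf E[F(X^{B,s})\mid\mathcal F_B]\le C_MW_B\,(\mathbf E_{T+s}F^2)^{1/2},\qquad \mathbf E_{T+s}F\le C_MW_B\,\mathbf E[F(X^{B,s})^2\mid\mathcal F_B]^{1/2}.$$

*Proof.* By Jensen's inequality we may average out $\Pi$. Let $\mathbf E^H$ refer to the zero-boundary pair plus a harmonic function $H$. Cut off $H-H'$ with a bump function at scale $\rho$. The Cameron–Martin formula and Cauchy–Schwarz give
$$\mathbf E^HF\le\exp\Big(C|H(0)-H'(0)|^2+C\rho^2\sup_{B(0,1/2)}|\nabla(H-H')|^2\Big)(\mathbf E^{H'}F^2)^{1/2},$$
with $C$ universal. Take $2C\rho^2\le a$. Let one of $H,H'$ be the harmonic part of $X^{B,s}$, and average the other over the law of $H_{\mathbb D}$. ∎

### Squares

Let $I_0$ be the centered closed square of side $\ell_0=\rho/10$. Let $U$ be the interior of $5I_0$, and put $U_B=\phi_B(U)$. Fix an integer $K\ge1000/\rho$.

The *squares of generation $k\ge1$* are the closed grid squares of side $\ell_k=\ell_0K^{-k}$ tiling $\overline U$. Ancestors are strict ancestors. Let $B_I$ be the ball of radius $K^{-k}$ concentric with $I$, and abbreviate the index $B_I$ to $I$. If $I$ is a child of $J$, then $100B_I\subset3J$. For local $F$, write $F_I=F(X^I)$.

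Since $Q>2$, a Gaussian union bound gives, a.s. for large $k$,
$$\max_{I\text{ of generation }k}t_I\le-ck.\tag{1}$$

Suppose that each child $I$ of $J$ has an event $E_I$ which is a local event of $X^J$, with probability at least $1-\varepsilon$ at every level. Lemma 1 and Hölder's inequality give
$$\sum_{I\text{ child of }J}\mathbf E\big[e^{2|t_I-t_J|}W_I;E_I^c\mid\mathcal F_J\big]\le C\varepsilon^{1/4}W_J.\tag{2}$$
Fix $\varepsilon_*$ with $C\varepsilon_*^{1/4}\le1/2$. If also $E_I\in\mathcal F_I$, call the family *$\varepsilon$-reliable*. We declare $E_I$ true at levels where we do not use it.

**Lemma 2.** *For every $A$ there is $\varepsilon>0$ such that the following holds for every $\varepsilon$-reliable family. Except with probability $CK^{2(m+n)-An}$, each point of $\overline U$ lies in a square $I$ of generation in $(m,m+n]$ for which $E_I$ holds.*

*Proof.* Iterate (2) along a branch and take a union bound over branches. ∎

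A *circuit* for $I$ is a continuum in $5B_I\setminus4\overline B_I$ separating the two boundary circles. Its *filling* is the complement of its unbounded complementary component. Disjoint continua have disjoint or strictly nested fillings. Hence:

**(C)** If finitely many circuits have fillings with connected union $F$, then those with maximal fillings have connected union. This union contains $\partial F$, and its distance to any point of $F$ is at most the largest diameter of a circuit.

**Lemma 3.** *Let $\mathfrak d_1$ be a length pseudometric and $\mathfrak d_2$ a pseudometric. Suppose each point of $\overline U$ lies in a square $I$ of generation in $(n,2n]$ having a circuit of $\mathfrak d_2$-diameter at most $C\mathfrak d_1(\partial(2B_I),\partial(3B_I))$. Then*
$$\mathfrak d_2^U\le C\mathfrak d_1^U+4\sup\{\mathfrak d_2^U(u,v):|u-v|\le20K^{-n}\}.$$

*Proof.* Given a path in $\overline U$, choose such a square $I$ containing its starting point. Follow the path until it leaves $3B_I$, and repeat. Apply (C) to the circuits of the completed stages. A wired distance involves at most two such paths. ∎

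## 3. A convergence criterion

For each $T\ge0$, suppose a configuration at level $T$ is coupled with a connected graph and a surjection from $\mathbb C$ onto its vertices. Let $d_T$ be $e^{-\xi T}$ times the graph distance, pulled back to $\mathbb C$. Put $d_T^{B,s}=e^{-\xi s}d_T^{U_B}\circ\phi_B$. We make three hypotheses.

**(H1) Rare defects.** There are:

- a local event Def with $\mathbf P_t[\mathrm{Def}]\le Ce^{-ct}$;
- a local variable $Y$, tight over any set of levels bounded above;
- events $\Omega_T$ of probability tending to $1$.

Call $J$ *defective* if $\mathrm{Def}_J$ holds. Call a square $I$ of generation $k$ *clean* if for each $1\le i<k$ there is a non-defective grid square $J$ of generation $i$, possibly outside $U$, with $I\subset5J$. On $\Omega_T$, every clean $I$ satisfies:

(a) if $u\in I$ and $d_T(u,v)\le e^{-\xi T}$, then $v\in3I$;

(b) $d_T(u,v)\le e^{-\xi T}Y_I$ for all $u,v\in I$.

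**(H2) Polynomially small sets.** For each $\zeta>0$, we have $\sup\{d_T^U(u,v):|u-v|\le e^{-\zeta T}\}\to0$ in probability.

**(H3) Asymptotic locality.** For open $V\Subset V'\subset B(0,\rho)$ there are probability kernels $\pi_T^V$ from $X|_{V'}$ to pseudometrics. Write $\pi_T$ for the kernel of $(U,B(0,\rho))$. For every $s$, the kernel of $(U_B,\rho B)$ is the rescaling of $\pi_{T+s}(X^{B,s})$. Moreover:

(a) If $V_1',V_2'$ have disjoint closures and $\Phi,F_1,F_2$ are bounded, then
$$\mathbf E\big[\Phi(X)\big(F_1(d_T^{V_1})F_2(d_T^{V_2})-\pi_T^{V_1}F_1\cdot\pi_T^{V_2}F_2\big)\big]\to0.$$

(b) There are local functions $\Delta_t(X)\in[0,1]$, tending to $0$ in probability as $t\to\infty$, with the following property. If $F\in[0,1]$ is a function of $X|_U$ and a pseudometric, then
$$\mathbf E[F(X^{I,s},d_T^{I,s});\ \Omega_T,\ I\text{ clean}\mid\mathcal F_I]\le\mathbf E[(\pi_{T+s}F+\Delta_{T+s})(X^{I,s})\mid\mathcal F_I].$$

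**Theorem C.** *Under (H1)–(H3), $d_T^U\to\kappa D^U$ uniformly in probability. The constant $\kappa\in(0,\infty)$ depends only on the kernels $\pi_T$.*

Sections 4–7 prove this.

## 4. Boxes near a geodesic, and stability

Fix $x,y\in7I_0$, and let $P$ be the $D$-geodesic between them, parametrized by length. Let
$$N_I=\{D(x,2\overline B_I)+D(y,2\overline B_I)\le D(x,y)\}.$$
This event holds if $P$ meets $I$. It is unchanged if $D(x,y)$ is replaced by the infimal length of paths avoiding $2\overline B_I$. Hence $N_I\in\mathcal F_I$.

For $t_0\in\mathbb R$ and $\theta\in(0,1]$, put $\varphi(t)=e^{-\theta|t-t_0|}$.

**Proposition 4.** *Summing over all generations, and uniformly in $t_0,x,y$,*
$$\sum_I\mathbf E[\varphi(t_I)S_IW_I;N_I]\le C_\theta.$$

Now let Mark be a local event. Let $\hat D^n$ be obtained from $D$ by making travel free inside $3I$, for every marked square $I$ of generation at most $n$.

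**Proposition 5.** *Given $c_0,\beta>0$, there is $\varepsilon>0$ with the following property. Suppose that, for some $T_1$, we have $\mathbf P_t[\mathrm{Mark}]\le\varepsilon e^{-c_0|t-T_1|}$ for all $t$. Then for all $n$ and all levels $T$,*
$$\mathbf P_T\Big[\sup_{7I_0\times7I_0}(D-\hat D^n)>\beta\Big]\le\beta.$$

*Proof of both propositions.* We prove Proposition 5 by induction on $n$, for all levels at once. We may assume $\beta$ is small. Put $t_0=T_1-T$. The case without marks will give Proposition 4.

**Step 1: removing long-range dependence.** Call $J$ *flagged* if $3J$ contains a marked square of the next generation. Define $\hat D_I$ like $\hat D^n$, but ignore:

- all marks in generation $1$;
- for each ancestor $J$ of $I$, the next-generation marks in $3J$.

In this proof, define $N_I$ using $\hat D_I$. Every mark that affects $\hat D_I$-lengths outside $2B_I$ is determined outside $B_I$. So $N_I\in\mathcal F_I$.

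If $I$ is a child of $J$, then $\hat D_I$ and $\hat D_J$ give the same lengths outside $B_J$, and they coincide unless $J$ is flagged. In particular $N_I\subset N_J$. Summing over generations at most $n$, put
$$Z_I=\varphi(t_I)S_IW_I1_{N_I},\qquad\Sigma=\sum_I\mathbf EZ_I<\infty,\qquad R=\sum_{J\text{ flagged}}\operatorname{diam}_D(3J)1_{N_J}.$$

By Lemma 1, flagging has probability at most $C\varepsilon^{1/2}e^{-c_0|t-T_1|/2}$ at level $t$. Choose $\theta$ small in terms of $c_0$. Then (F2), Hölder's inequality and Lemma 1 give
$$\mathbf ER\le C\varepsilon^c\,\Sigma.\tag{3}$$

Suppose generation $1$ has no marks. If a $\hat D^n$-geodesic meets $3I$ with $I$ marked, let $J$ be the earliest flagged ancestor of $I$. Then $\hat D_J=\hat D^n$, so $N_J$ holds, and $3I\subset3J$. Collapsing a set lowers distances by at most its diameter. Hence
$$D(x,y)-\hat D^n(x,y)\le R.\tag{4}$$

**Step 2: good squares.** Let $I$ be a child of $J$, and measure distances in units of $S_J$. Call $I$ *good* if the following hold.

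1. $W_I$, $|t_I-t_J|$ and $\operatorname{diam}_D(7\overline B_I)$ are at most $M$.
2. The $\hat D_I$-distance across $(i+1)B_I\setminus iB_I$ is at least $1/M$ for $i=2,5,7$.
3. After subtracting $f_I=f\circ\phi_I^{-1}$ from $h$, the disk $(3+s)\overline B_I$ has $D$-diameter at most $1/M$. Also $|(h,f_I)_\nabla|\le M_1$.
4. No square meeting $4B_I$ in the $m$ generations after that of $I$ is marked.

We choose the parameters so that goodness fails with probability at most $\varepsilon_*$.

First choose $M$ so that 1 is likely, and so that 2 is likely for $D$ with $2/M$ in place of $1/M$. For small $\beta$, the induction hypothesis applied to $X^J$ then makes 2 likely.

Next take $s$ small. Take a smooth $f\ge0$, supported in $B(0,3)$ and equal to a large constant on $B(0,3-s/2)$. By continuity of $D$ and Weyl scaling, 3 is likely for large $M_1$.

Finally choose $m$ with $K^{-m}<s$. Condition 4 is likely if $\varepsilon$ is small.

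By (2), squares that are not good contribute at most $\Sigma/2$ to $\Sigma$. Generation $1$ contributes $O(1)$. So do the squares with $x$ or $y$ in $8\overline B_I$: there are boundedly many in generation $k$, and $\mathbf E[S_IW_I]\le CK^{-k\xi(Q-\xi)}$.

**Step 3: attracting the geodesic.** Call $I$ *pivotal* if:

- $x,y\notin8\overline B_I$, and every $\hat D_I$-geodesic from $x$ to $y$ meets $5\overline B_I$;
- the crossing distances in 2 for $i=5,7$ are at least $S_I/M_2$;
- $\operatorname{diam}_D(7\overline B_I)\le M_2S_I$.

Suppose $I$ is good, $N_I$ holds, and $x,y\notin8\overline B_I$. Let $L$ be the infimal $\hat D_I$-length of paths from $x$ to $y$ avoiding $5\overline B_I$. By $N_I$ and 2,
$$\hat D_I(x,(3+s)\overline B_I)+\hat D_I(y,(3+s)\overline B_I)\le L-2/M.$$

Subtract $f_I$ from $h$ and resample $\Pi$ in $3B_I$. This does not change $L$. By 4, it does not increase the left side. By 3, the new distance from $x$ to $y$ is less than $L$. So $I$ becomes pivotal, for a suitable constant $M_2$.

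The Cameron–Martin density is bounded on 3, and $t_I$ changes by a constant. Therefore
$$\mathbf E[Z_I;I\text{ good}]\le C\,\mathbf E[\varphi(t_I)S_I;I\text{ pivotal}].\tag{5}$$

**Step 4: counting pivotal squares.** Fix $j\in\mathbb Z$, and consider the pivotal squares with $t_I\in[j,j+1)$. We claim that their balls $6B_I$ have bounded overlap.

This is clear within one generation. If balls from distinct generations share a point, their annuli $8B_I\setminus7B_I$ are nested. The crossing distances of the smaller annuli sum to at most the diameter of the largest $7\overline B_I$. All these quantities are comparable to $e^{\xi j}$, which proves the claim.

Group the squares according to their latest flagged ancestor $J$. All squares in a group share one metric $\hat D_I$. A geodesic for it spends length at least $S_I/M_2$ in $6B_I$ for each pivotal $I$ in the group. It spends at most $\operatorname{diam}_D(3J)$ in $3J$, and can visit $3J$ only on $N_J$. For the group with no flagged ancestor, use the bound $D(x,y)$ instead. Summing over $j$ gives
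$$\sum_{I\text{ pivotal}}\varphi(t_I)S_I\le C(D(x,y)+R).$$

**Step 5: closing the induction.** Together with (3) and (5), this yields
$$\Sigma\le C+\tfrac12\Sigma+C\varepsilon^c\Sigma.$$
Thus $\Sigma\le C$ for small $\varepsilon$, uniformly in $n$ and $T$. Without marks, $R=0$ and $\theta$ is arbitrary, which proves Proposition 4.

In general $\mathbf ER\le C\varepsilon^c$. Apply (4) to all pairs in a fine finite net of $7I_0$. Since $\hat D^n\le D$ and $D$ is continuous, the induction closes for small $\varepsilon$. ∎

Let $\mathscr S(t_0)$ consist of the first square along each branch with $t_I\le t_0$. By (1), it is a finite tiling of $\overline U$.

**Corollary 6.** *For $t_0\le0$,*
$$\sum_I\mathbf E[e^{\xi t_0}W_I;\ I\in\mathscr S(t_0),\ N_I]\le C.$$
*The contribution of $\{W_I>M\text{ or }t_I<t_0-M\}$ tends to $0$ as $M\to\infty$, uniformly in $t_0$.*

*Proof.* Generation $1$ is immediate. Otherwise the parent $J$ satisfies $t_J-t_I\ge t_J-t_0>0$. Lemma 1 and Gaussian tails bound the conditional expectation given $\mathcal F_J$ by $C\varphi(t_J)S_JW_J1_{N_J}$. For the second claim, Hölder's inequality gives an extra factor $o_M(1)$. Apply Proposition 4. ∎

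## 5. Comparison up to constants

Fix $\theta$ smaller than half the exponent in (H1), and put $\psi(t)=e^{-\theta(t-t_0)}$.

**Lemma 7 (detours).** *Let $t_0\le0$, and let "$I$ is shielded" be an $\varepsilon_*$-reliable family. Suppose some squares are declared obstacles, with*
$$\mathbf P[I\text{ is an obstacle}\mid\mathcal F_I]\le\varepsilon W_I\psi(t_I).$$
*The shield of an obstacle is the smallest shielded square containing it.*

(a) *Except with probability $C_m\varepsilon$, every obstacle has a shield of generation greater than $m$.*

(b) *We have $\mathbf E\sum S_J\le C\varepsilon$, where the sum is over shields that meet $P$ and whose parent $J$ has $t_J>t_0$.*

*Proof.* Let $\Psi_J$ count the obstacles $I\subseteq J$ for which no square $I'$ with $I\subseteq I'\subsetneq J$ is shielded. Then
$$\Psi_J=1_{J\text{ obstacle}}+\sum_{I\text{ child of }J}1_{I\text{ not shielded}}\Psi_I.$$
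Truncate at a finite generation and induct toward the root using (2). This gives $\mathbf E[\Psi_J\mid\mathcal F_J]\le2\varepsilon W_J\psi(t_J)$.

Summing over generations at most $m$ proves (a). Every shield $I$ has $\Psi_I\ge1$. Condition on $\mathcal F_I$ and then on $\mathcal F_J$, and apply Proposition 4, to obtain (b). ∎

Call $I$ *safe* if it is clean and $Y_I\le\Lambda$.

**Lemma 8.** *For every $\varepsilon_0\in(0,\varepsilon_*]$ there are $T_1,\Lambda,M$ such that, at every level $T>T_1$, the following has probability at least $1-\varepsilon_0$. Each child of $I_0$ has a circuit covered by at most $Me^{\xi(T-T_1)}$ safe squares.*

*Proof.* Put $t_0=T_1-T$, and charge $e^{\xi t_0}$ for each safe square. At first, also allow the squares of generation $n$ with $t_I>t_0$, free of charge. We induct on $n$, for all levels at once. By (1), letting $n\to\infty$ then proves the lemma.

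For a child $I$ of $J$, say that $I$ is shielded if $X^J$ has the required circuit for $I$. Such a circuit costs at most $MS_J$. By the induction hypothesis, this family is $\varepsilon_0$-reliable in generations $2,\dots,n$.

Join finitely many closely spaced points on each circle $\partial(4.5B_I)$, for $I$ a child of $I_0$, by geodesics. With probability at least $1-\varepsilon_0/4$, they form loops going around the annuli $4.7B_I\setminus4.3B_I$.

For each point of these loops, follow a branch to the first square that is defective, has $t_I\le t_0$, or has generation $n$. This square is clean. It is safe, free, or an obstacle, where *obstacle* means a square of generation at most $n$ satisfying
$$\{t_I>t_0,\ I\text{ defective}\}\quad\text{or}\quad\{t_I\le t_0,\ Y_I>\Lambda\}.$$
By Lemma 1, the hypothesis of Lemma 7 holds for any given $\varepsilon$, once $T_1$ and then $\Lambda$ are large.

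Except with probability $C\varepsilon$, all obstacles have shields. The ancestors of the shields just encountered are non-defective, so the safe squares in their circuits are also safe in the original configuration. Add the fillings of these circuits to the loops and take outer boundaries. We obtain circuits covered by safe and free squares.

By Corollary 6 and Lemma 7, their expected cost is at most $C_1(1+M\varepsilon)$. Here $C_1$ depends on $\varepsilon_0$ but not on $T_1,\Lambda,M,n$. Take $M=8C_1/\varepsilon_0$, then $\varepsilon\le1/M$ small, and use Markov's inequality. ∎

From now on "shielded" refers to Lemma 8. Suppose $I$ is shielded, its parent $J$ has level above $T_1$, and $I$ has no defective ancestor. Then on $\Omega_T$,
$$I\text{ has a circuit of }d_T^U\text{-diameter at most }CS_J.\tag{6}$$

**Proposition 9.** *There is $C_0$ such that*
$$C_0^{-1}D^U-o(1)\le d_T^U\le C_0D^U+o(1),$$
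*with errors tending to zero uniformly in probability.*

*Proof.* Take $n=\lfloor\zeta T\rfloor$ with $\zeta$ small. By a union bound, with probability tending to $1$, all squares of generation at most $2n$ have $t_I>-T/2$ and are non-defective.

For the upper bound, apply Lemma 2 to the events that $I$ is shielded and $D(\partial(2B_I),\partial(3B_I))\ge S_J/M'$. Then use (6), Lemma 3 and (H2).

For the lower bound, choose new large constants $T_1,\Lambda$, and put $t_0=T_1-T$. Mark $I$ if
$$\{t_I>t_0,\ I\text{ defective}\}\quad\text{or}\quad\{t_I\le t_0,\ \operatorname{diam}_D(3I)>\Lambda e^{\xi t_0}\}.$$
By (H1) and (F2), Proposition 5 applies with $\varepsilon$ as small as we wish. Let $\hat D=\hat D^N$, where $N=N(T)$ exceeds the depth of $\mathscr S(t_0)$ with probability tending to $1$.

For $u\in\overline U$, apply (H1a) to the first square on its branch that is defective or has $t_I\le t_0$. It shows that one graph step from $u$ has $\hat D$-length at most $\Lambda e^{\xi t_0}$. Thus $\hat D^U\le C(d_T^U+e^{-\xi T})$.

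Now consider the events that $I$ has a circuit of $D$-length at most $M'S_J$, and that crossing $3B_I\setminus2B_I$ costs at least $S_J/M'$ in the collapsed metric of $X^J$. By Proposition 5 they are as reliable as we wish. The first $2n$ generations have no marks, so Lemmas 2 and 3 give $D^U\le C\hat D^U+o(1)$. ∎

## 6. Every subsequential limit is a multiple of $D^U$

By Proposition 9, every sequence of levels tending to infinity has a subsequence $T_n$ with the following property. For each $j\in\mathbb Z$, the pair $(X,d^U_{T_n+j})$ converges in law, with the uniform topology in the second coordinate.

Let $\mathbf Q_j$ be the law of the limit $(X,\tilde D)$, and let $\pi^j(X)$ be the conditional law of $\tilde D$. The limit is a geodesic metric on $\overline U/\partial U$ with
$$C_0^{-1}D^U\le\tilde D\le C_0D^U.$$

Since the law of $X$ is fixed, we may test this convergence against bounded measurable functions of $X$. By (H3a), the kernels applied to bounded continuous functions converge weak-$*$ in $L^\infty$. Such limits preserve measurability and survive absolutely continuous changes of law. They also preserve the product in (H3a), because the restrictions of $X$ to separated sets have a joint law absolutely continuous with respect to the product of its marginals. We obtain:

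**(L1)** For open $V\subset U$, the law of $\tilde D^V$ under $\pi^j(X)$ depends only on $X$ in any neighborhood of $\overline V$.

**(L2)** Work under $\mathbf Q_0$. For $2\overline B_I\subset U$, put $\mathcal F_I^+=\mathcal F_I\vee\sigma(\tilde D^{U\setminus2\overline B_I})$. The law of $X$ given $\mathcal F_I^+$ equals its law given $\mathcal F_I$. For $B\subset B_I$, the law of $\tilde D^{B,j}$ given $X$ and $\mathcal F_I^+$ is $\pi^j(X^{B,j})$.

Fix $\lambda>0$, and consider the condition
$$\text{for all }\beta>0,\qquad\mathbf Q_j[\tilde D\ge\lambda D^U-\beta]\to1\quad\text{as }j\to-\infty.\tag{7}$$
We show that, $\mathbf Q_0$-a.s., $\tilde D\ge\lambda D^U$ if (7) holds and $\tilde D\le\lambda D^U$ if it fails. Since $\lambda$ is arbitrary, this gives $\tilde D=\kappa D^U$ with $\kappa$ deterministic.

**Lemma 10.** *If (7) holds, then $\tilde D\ge\lambda D^U$ a.s.*

*Proof.* For a child $I$ of $J$, put $j=\lfloor t_J\rfloor$ and $\mathcal A=5B_I\setminus3\overline B_I$. Measure distances in units of $e^{\xi j}$. Call $I$ good if:

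- $D(\partial(4B_I),\mathcal A^c)\ge1/M$;
- some loop around $6B_I\setminus5B_I$ has $D$-length at most $M$;
- $\tilde D^{\mathcal A}\ge\lambda D^{\mathcal A}-\beta$.

This event belongs to $\mathcal F_I^+$. For a fixed large $M$ and any $\beta$, it has high $\mathbf Q_j$-probability once $j$ is sufficiently negative. By (L2), the proof of Lemma 2 applies with $\mathcal F^+$. By (1) and Borel–Cantelli, every point of $U$ lies in infinitely many good squares.

Let $\Gamma$ be a unit-speed $\tilde D$-geodesic. Let $s$ be an interior time with $\Gamma(s)\in U$ at which the Lipschitz function $F=D^U(\Gamma(0),\Gamma(\cdot))$ is differentiable. Take a small good square $I\ni\Gamma(s)$.

The loop shows that all visits of $\Gamma$ to $5\overline B_I$ occur within time $C_0M$ of $s$. Take $u\in\Gamma\cap\partial(4B_I)$, and let $v$ be the next point of $\Gamma$ with $D(u,v)=1/M$. Then
$$\tilde D(u,v)\ge(\lambda-\beta M)D(u,v).$$
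For $\beta<\lambda/M$, this time interval is at least a fixed fraction of its distance from $s$. Hence $F'(s)\le1/(\lambda-\beta M)$. Integrate and let $\beta\to0$. ∎

For the rest of this section, assume that (7) fails. Write $\tilde D(\cdot,\cdot;V)$ for distance using paths in $V$.

**Lemma 11 (a pattern).** *There are disjoint closed squares $O_1,O_2\subset U$, open sets $V\Subset V'\Subset U$, constants $L,R,p>0$, an infinite set $\mathcal J$ of negative integers, and local events $E_j$ of probability at least $p$ for $j\in\mathcal J$, such that:*

(i) *Disjoint arcs join the two squares to $\partial B(0,1/2)$, each avoiding $\overline{V'}$ and the other square.*

(ii) *On $E_j$, every point of $O_1$ is joined to every point of $O_2$ within $O_1\cup V\cup O_2$ by a path of $D$-length at most $R$. Also, with $\omega_i$ the internal $D$-diameter of $O_i$,*
$$L+C_0(\omega_1+\omega_2)+p\le\lambda D^U(O_1,O_2).$$

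(iii) *On $E_j$, we have $\pi^j(X)[\tilde D(O_1,O_2;V)<L]\ge p$. This conditional probability depends only on $X|_{V'}$.*

*Proof.* Along a sequence witnessing the failure of (7), take a limit $\mathbf Q_\infty$ of the $\mathbf Q_j$. With positive $\mathbf Q_\infty$-probability, $\tilde D(u,v)<\lambda D^U(u,v)$ for some $u,v$. After splitting and trimming their geodesic, we may assume it lies in $U$.

Choose small dyadic squares containing its endpoints. By (F2), the inequality in (ii) holds with some rational $L>\tilde D(u,v)$ and some $p>0$. Trim the geodesic to an arc meeting the squares only at its ends. The squares and this arc form a dumbbell, so the arcs in (i) exist for small connected neighborhoods $V\Subset V'$ of the arc. The first part of (ii) holds for large $R$.

All these data can be taken from countable families. So one deterministic choice works with positive probability.

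The condition $\tilde D(O_1,O_2;V)<L$ says that there is a chain in $V$ from $O_1$ to $O_2$ of total length less than $L$, with each step shorter than the distance to $V^c$. It is therefore open, and it depends only on $\tilde D^V$. The portmanteau theorem gives a uniform lower bound for the $\mathbf Q_j$-probability of this condition together with (ii). Condition on $X$, decrease $p$, and use (L1). ∎

Fix distinct $x,y\in U$. A *shortcut* is an interval $[s_1,s_2]$ of positive length with
$$\tilde D(P(s_1),P(s_2))\le\lambda(s_2-s_1).$$

**Lemma 12 (insertion).** *For every $M$ there are $A,c>0$ with the following property. Let $j\in\mathcal J$, $x,y\notin B_J$ and $2\overline B_J\subset U$. Suppose*
$$j+A\le t_J\le j+A+M,\qquad W_J\le M,\qquad\mathbf P[P\cap J\ne\emptyset\mid\mathcal F_J]\ge1/M.\tag{8}$$
*Then, with conditional probability at least $c$ given $\mathcal F_J^+$, the path $P$ has a shortcut inside $B_J$ that spends time at least $cS_J$ in the interior of $J$.*

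*Proof.* Let $B$ be the ball concentric with $J$ whose radius is the side of $J$. Use coordinates in which $B=\mathbb D$, write $B_r=B(0,r)$, and measure distances in units of $S_J$. By Lemma 1, we may discard local events of $X^J$ of sufficiently small probability.

**Step 1: the outside.** Let $N$ be the event $D(x,\overline B_1)+D(y,\overline B_1)\le D(x,y)$. Choose $M'$ large, and then $\sigma$, $s<1/100$ and $\tau\le\sigma$ successively small. With conditional probability at least $1/(2M)$, the event $N$ and the following $\mathcal F_B$-measurable conditions hold.

- $W_B\le M'$, $|t_B-t_J|\le M'$ and $D(\partial B_1,\partial B_2)\ge\sigma$.
- Points of $\partial B_2$ within Euclidean distance $10s$ are joined in $B_3\setminus\overline B_1$ by a path of length at most $\sigma/2$.
- ($*$) Every path meeting $\overline B_3\setminus B_{3/2}$ with Euclidean diameter at least $s$ has length greater than $\tau$.

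Put $\ell=D(x,B_2)+D(y,B_2)$. By $N$, every path from $x$ to $y$ avoiding $\overline B_1$ has length at least $\ell+2\sigma$. Consequently:

($**$) If $z_1,z_2\in\partial B_2$ are joined to $x,y$ outside $B_2$ with total length at most $\ell+\tau$, then $|z_1-z_2|>10s$.

**Step 2: the pattern.** Choose $A$ with $Re^{-\xi A}\le\tau/2$. By the second inequality of Lemma 1, the above conditions hold together with $X^{B,j}\in E_j$ with conditional probability at least some $c_1>0$.

**Step 3: highways and walls.** Make the following choices in order, discarding conditional probability at most $c_1/2$.

First choose $\zeta<s/4$ so that each point of $\partial B_2$ is joined to all points within $2\zeta$ by paths outside $B_{1.8}$ of length at most $\tau/8$. From a fixed $\zeta$-net of $\partial B_{2-\zeta}$, pick $a_1,a_2$ within $2\zeta$ of the points of $\partial B_2$ that are $D$-closest to $x,y$. By ($**$), $|a_1-a_2|\ge9s$.

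For each possible pair, use (i) to fix disjoint arcs from $a_i$ to $O_i$ that are radial outside $B_1$. Fix neighborhoods $H_i'\Subset H_i$ of these arcs, contained in their $\zeta/2$-neighborhoods. Make them so thin that $H_i$ is at distance at least $3r_0>0$ from $V'\cup O_{3-i}\cup H_{3-i}$.

Next choose $b$ so large that:

- the ends of each arc are joined in $H_i'$ with length at most $e^{\xi b}\tau/8$;
- every path in $B_2$ of diameter at least $r_0$ has length greater than $e^{-\xi b}\tau$.

Finally choose $\varepsilon<r_0$ so small that
$$\omega:=e^{\xi b}\sup\{D(w,w'):w,w'\in B_2,\ |w-w'|\le\varepsilon\}\le\frac{p\,e^{-\xi(A+M)}}{2(C_0+\lambda)}.$$

Put $Z=H_1\cup O_1\cup V'\cup O_2\cup H_2$. Fix a smooth $f$, supported in $B_2$ with $|f|\le b$, such that:

- $f=-b$ on $H_1'\cup H_2'$, and $f\ge0$ off $H_1\cup H_2$;
- $f\le0$ on $Z$ and outside $B_{1.8}$;
- $f=b$ at points of $B_{3/2}$ at distance at least $\varepsilon$ from $Z$.

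In particular, $f=0$ on $V'$.

**Step 4: the new geodesic.** Let $P'$ be a $D_{h+f}$-geodesic from $x$ to $y$. The route through $Z$ shows that its length is at most $\ell+\tau$. Let $z_1,z_2$ be its first and last points in $\overline B_2$. The part between them has length at most $\tau$, and $|z_1-z_2|>10s$ by ($**$).

By ($*$), this part meets $H_1\cup H_2$ within Euclidean distance $s$ of each end. A visit to $H_i$ places that end within $3s$ of $a_i$. So the two ends use different highways.

Take a subpath from $\overline H_1$ to $\overline H_2$ avoiding $H_1\cup H_2$. Along it $f\ge0$. By ($*$) and the separation of the radial parts of the highways, it stays in $B_{3/2}$. It comes within $\varepsilon$ of each $O_i$, say at $w_i$. Otherwise it would travel Euclidean distance $r_0$ through $\{f=b\}$, at a cost exceeding $\tau$.

Put $e_j=e^{\xi j}/S_J$, and evaluate the quantities in (ii) at $X^{B,j}$. Between $w_1$ and $w_2$, the path $P'$ spends time at least
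$$e_jD^U(O_1,O_2)-2\omega\ \ge\ \lambda^{-1}\big(e_jL+C_0e_j(\omega_1+\omega_2)+2C_0\omega\big)\tag{9}$$
in $U_B\subset\operatorname{int}J$. Moreover, $w_i$ is within new distance $e_j\omega_i+\omega$ of every point of $O_i$.

**Step 5: changing measure.** There are finitely many choices of $f$, with bounded Dirichlet norms. By Cameron–Martin and Cauchy–Schwarz, the field itself has the form $h+f$ described above with conditional probability bounded below.

Since $f=0$ on $V'$, the bound in (iii) still holds. By (L2), with further conditional probability at least $p$, the two squares are at $\tilde D$-distance less than $e_jL$. Together with $\tilde D\le C_0D$ and (9), this shows that the segment between $w_1$ and $w_2$ is a shortcut. ∎

**Lemma 13.** *If (7) fails, then $\tilde D\le\lambda D^U$ a.s.*

*Proof.* Let $\mathbf M$ be the finite measure given by $\mathbf Q_0$ followed by Lebesgue measure on the times $s$ with $P(s)\in U$. Let $I_k$ be the half-open square of generation $k$ containing $P(s)$. Let $\mathcal G_k$ be generated by $I_k$ and, on $\{I_k=I\}$, by $\mathcal F_I^+$.

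This is a filtration. Its limit determines $P(s)$, $D$ and $\tilde D$, because collapsing a shrinking ball changes distances by $o(1)$. So it also determines $P$ and $s$.

Let $\Lambda_I$ be the time $P$ spends in $I$, and put $q_I=\mathbf P[P\cap I\ne\emptyset\mid\mathcal F_I]$. Since $\Lambda_I\le\operatorname{diam}_D(I)$, Hölder's inequality, (F2) and Lemma 1 give
$$\mathbf E[\Lambda_I\mid\mathcal F_I^+]\le CS_IW_Iq_I^c1_{N_I}.\tag{10}$$

Take $t_0=j+A+M$. By (10) and Corollary 6, the square of $\mathscr S(t_0)$ containing $P(s)$ satisfies (8) outside a set of $\mathbf M$-measure $o_M(1)$, uniformly as $j\to-\infty$. By Fatou's lemma, outside a set of measure $o_M(1)$ this happens for infinitely many $j\in\mathcal J$.

Let $A_m$ be the event that $s$ belongs to a shortcut inside $B_{I_m}$. If $k\ge m$ is large and $I_k$ satisfies (8), then Lemma 12 and (10) give
$$\mathbf M[A_m\mid\mathcal G_k]\ge c^2/(CM).$$
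By Lévy's zero–one law, $A_m$ holds a.e. where this occurs infinitely often. Letting $M\to\infty$, we see that every $A_m$ holds $\mathbf M$-a.e.

Thus the Lipschitz function $s\mapsto\tilde D(x,P(s))$ has derivative at most $\lambda$ for a.e. $s$ with $P(s)\in U$. It is constant on the remaining times. Hence $\tilde D(x,y)\le\lambda D(x,y)$. By continuity this holds for all pairs, and wiring gives the claim. ∎

## 7. The constant does not depend on the subsequence

Suppose $d_T^U\to\kappa D^U$ along one sequence and $d_T^U\to\kappa'D^U$ along another. By symmetry, it suffices to prove $\kappa'\le\kappa$.

Fix $\varepsilon>0$. Take a large $T_*$ in the first sequence, let $T>T_*$, and put $t_0=T_*-T$. Call $I$ *accurate* if
$$D(I,U_I^c)\ge\sigma e^{\xi t_0},\qquad\sup|d_T^{U_I}-\kappa D^{U_I}|\le\beta e^{\xi t_0}.$$
Declare $I$ an obstacle in either of two cases:

- $t_I>t_0$ and $I$ is defective;
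- $t_I\le t_0$, $\Omega_T$ holds, and $I$ is clean but not accurate.

We check the hypothesis of Lemma 7. The first case is as in Lemma 8. In the second case the bound is trivial if $W_I>M$ or $t_I<t_0-M$, for large $M=M(\varepsilon)$. For the remaining squares, choose $\sigma$ small and $\beta<\sigma\min(\varepsilon,\kappa/4)$. By (H3a), $\pi_{T_*}$ concentrates near $\kappa D^U$ as $T_*\to\infty$ along the first sequence. So (H3b) with $s=t_0$, followed by Lemma 1, gives the bound for large $T_*$.

Choose $x\ne y$ so that $D(x,y)<D(x,U^c)$ has positive probability, and work on this event. For each point of $P$, consider the first square on its branch that is defective or has $t_I\le t_0$. Except with probability $C_m\varepsilon+o(1)$, this square is accurate or has a shield of generation greater than $m$ to which (6) applies.

Follow $P$. Cross each component of the union of the shields' fillings from first entry to last exit, using (C). Elsewhere take steps of $D$-length $\sigma e^{\xi t_0}/2$, stopping early on reaching a filling or $y$.

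Each step starts in an accurate square. Since $\beta<\kappa\sigma/4$, its wired distance is not attained through the boundary. So its $d_T$-cost is at most $\kappa$ times its length, plus $\beta e^{\xi t_0}$. There is at most one incomplete step per component, and one at the end. Hence
$$d_T^U(x,y)\le(\kappa+2\varepsilon)D(x,y)+C\sum S_J+\beta e^{\xi t_0}+2\sup_{|u-v|\le20K^{-m}}d_T^U(u,v).$$
The last term covers endpoints lying inside fillings. Lemma 7 gives $\mathbf E\sum S_J\le C\varepsilon$.

Let $T\to\infty$ along the second sequence, then $\varepsilon\to0$, then $m\to\infty$. We obtain $\kappa'\le\kappa$. This proves Theorem C. ∎

## 8. Liouville graph distance and mated-CRT maps

### Common setup

For the maps, let $h$ be the quantum cone in its circle-average embedding. In $\mathbb D$ it is a whole-plane GFF plus $-\gamma\log|\cdot|$. Let $\eta$ be the space-filling $\mathrm{SLE}_{16/\gamma^2}$ generated by $g$, parametrized by $e^{\gamma T}\mu$ with $\eta(0)=0$ [DMS]. We use:

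**(F4)** [GMS, Lemma 2.4] The flow lines of $g$ and the segments of $\eta$ inside an open set are determined by $g$ in any neighborhood of that set.

**(F5)** [GHM, §3], [GMS, §2] For each $\zeta>0$, with superpolynomially high probability as $r\to0$, every segment of $\eta$ of diameter $r$ in a fixed bounded set contains a disk of radius $r^{1+\zeta}$. So annuli of size $r$ are crossed at most $r^{-o(1)}$ times. With polynomially high probability as $\delta\to0$, segments of $\mu$-mass at most $\delta$ meeting a fixed compact subset of $\mathbb D$ have diameter at most $\delta^c$.

To apply Theorem C, zoom into a ball with closure in $\mathbb D\setminus\{0\}$. On $B(0,1/2)$, the zoomed fields have a law equivalent to that in Section 2. Reweight to that law, and extend the fields conditionally independently to obtain $X$. This preserves convergence in probability. Both laws have the same Markov property, so it also preserves conditional laws inside smaller balls.

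Each model will have a family of *zones*. They belong to a family of *potential zones*, whose members inside an open set are locally determined. Points at graph distance at most one will be linked by a chain of at most three zones.

Let Def be the event that some potential zone in $B(0,\rho)$ has diameter at least $\ell_2$. Let $\Omega_T$ be the event that all zones meeting $B(0,\rho)$ have diameter less than $\ell_2$. Induction through the squares witnessing cleanliness gives:

**(Z)** On $\Omega_T$, if $I$ is clean and of generation $k$, every zone meeting $\rho B_I$ has diameter less than $\ell_{k+1}$.

This implies (H1a).

### Liouville graph distance

The vertices are the points of $\mathbb C$. The zones and potential zones are the closed disks whose interiors have mass at most $\delta=e^{-\gamma T}$. Two points are adjacent if they lie in one zone. The bounds on Def and $\Omega_T$ follow from (F3).

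Subdivide a straight segment in $I$ greedily into diameters of zones. All but the last of these closed disks have mass at least $\delta$, and $\mu$ has no atoms. So (H1b) holds for every square, with $Y_I=1+e^{\gamma T}\mu(3I)$.

For (H3), take the point mass at the wired distance computed with disks in $V'$, and $\Delta=0$.

### Equidistribution of phases

The maps depend on the distant field through finitely many phases. Below, "small" means less than a small constant depending on $V,V'$. For $V=U_I$, the bound in (Z) will suffice.

**Lemma 14.** *Suppose that the maximal diameter of zones meeting $B(0,\rho)$ tends to zero in probability. Suppose that each pair $V\Subset V'$ has a compact set $F\subset V'$, finitely many phases $\vartheta_i\in\mathbb R/\mathbb Z$, and disks $O_i$ with disjoint closures in $V'\setminus F$, chosen from $g|_{V'}$, satisfying the following.*

1. *If the zones meeting $V'$ are small and an event $\mathcal C_T$ holds, then $d_T^V$ is a function of the phases, $g|_{V'}$ and $(h,\Pi)|_F$. The event $\mathcal C_T$ depends on the same data and has probability tending to $1$. These rules are covariant under zooming.*
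2. *We have $\vartheta=\lambda_T\mathsf Am+b \pmod 1$, where $\mathsf A$ is a unitriangular integer matrix and $\lambda_T\to\infty$. Each $m_i$ is the mass of $O_i$, or the quantum length in $O_i$ of a flow line through it. Both $\mathsf A$ and $b$ are measurable for the $\sigma$-algebra $\mathcal H$ generated by $g$, the configuration off the disks, and an independent variable. This also holds jointly for two separated regions.*

*Then (H3) holds.*

*Proof.* Define $\pi_T^V$ by using independent uniform phases and averaging over $\Pi$.

Given $\mathcal H$, the $m_i$ are independent, with laws determined by $X|_{V'}$. Each has a density, since it is a smooth increasing function, with positive derivative, of the Gaussian coefficient of a bump function in $O_i$.

If a random vector $m$ has a density, then $\lambda m$ modulo $1$ tends to the uniform law in total variation as $\lambda\to\infty$. To see this, approximate the density by step functions. The map $\vartheta\mapsto\mathsf A\vartheta+b$ preserves the uniform law.

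Let $\Delta_T$ be this total variation error plus the probability of $\mathcal C_T^c$ under uniform phases, capped at $1$. It is local and tends to zero in probability. This gives (H3b). Weighting by $\Phi(X)$ preserves the existence of a conditional density, which gives (H3a). ∎

### Mated-CRT maps

The cells are $\eta([k+\vartheta,k+1+\vartheta])$ for $k\in\mathbb Z$, with $\vartheta$ independent and uniform. By stationarity, the shift does not change the law of the rooted map. Cells are adjacent when they share a nontrivial boundary arc [DMS, GMS]. Assign each point to the cell containing it whose barycenter is lexicographically least.

The zones and potential zones are the segments of duration at most $1$. The required estimates are (F5).

The cells meeting a domain form a connected subgraph, because a compact totally disconnected set cannot separate a planar domain. So (H1b) holds for every square, with
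$$Y_I=e^{\gamma T}\mu(3I)+2\,\#\{\text{maximal segments of }\eta\text{ in }3I\text{ that meet }2I\}.$$

For Lemma 14, take $V\Subset V_1\Subset\operatorname{int}F$. The *strands* are the finitely many components of $\eta^{-1}(F)$ that visit $\overline V_1$. The phases are their starting times relative to the cell grid. When zones are small, strands and phases determine the cells near $V$.

Just before each strand, $\eta$ fills a disk $O_i$ in $V'\setminus F$. Its mass contributes to the starting times of this strand and all later ones. The phase at a point preceding all these disks is uniform and independent of the configuration. This verifies condition 2.

### (H2) for these two models

Here (H1b) holds without cleanliness. Use Lemma 8 at levels above $T_1$, and tightness of $Y$ at lower levels. We obtain arbitrarily reliable events on which $I$ has a circuit of $d_T^U$-diameter at most $M(S_J+e^{-\xi T})$.

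Let $n=\lceil\zeta'T\rceil$, and let $\omega_k$ be the modulus of continuity of $d_T^U$ at scale $20K^{-kn}$. By (F3) and (F5), there is a fixed $k_1$ with $\omega_{k_1}\le e^{-\xi T+o(T)}$ with high probability.

Apply Lemma 2 in each window $(kn,(k+1)n]$ with $k\le k_1$. Following straight segments as in Lemma 3, and using (1), gives
$$\omega_{k-1}\le CMK^{4n}(e^{-ckn}+e^{-\xi T})+4\omega_k.$$
Iterate this boundedly many times, down to $K^{-kn}\approx e^{-\zeta T/2}$. Taking $\zeta'$ small compared with $\zeta$ proves (H2).

## 9. The spanning-tree-weighted map

Now $\gamma=\sqrt2$ and $n=e^{\gamma T}$. We use two more facts.

**(F6)** [DMS, Ben] The boundary length process $Z=(L,R)$ of $\eta$ for $h+T$ is, after a constant normalization, a standard two-sided planar Brownian motion. It determines the curve-decorated surface. Put
$$d_L(s,t)=L_s+L_t-2\min_{[s,t]}L,$$
and define $d_R$ similarly. These pseudometrics encode two trees, whose skeletons are embedded disjointly as flow lines of $g$. We have $\eta(s)=\eta(t)$ exactly when $d_L(s,t)=0$ or $d_R(s,t)=0$. Tree length is quantum length. It is local, and adding $f$ to the field weights it by $e^{\gamma f/2}$.

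**(F7)** [GP, §§2–3], using [GHS19, GHS20]. Mullin's bijection encodes the UITM by a two-sided simple random walk $\mathcal S=(\mathcal L,\mathcal R)$ on $\mathbb Z^2$. Vertices are classes of times under $d_{\mathcal L}=0$. Each step of $\mathcal L$ traverses a tree edge. Each matched pair of up and down steps of $\mathcal R$ gives an edge between the vertices at those two times. For every $\zeta>0$, the vertices visited in $m$ consecutive steps have diameter at most $m^{1/d_\gamma+\zeta}$ with superpolynomially high probability.

### A random walk that tracks Brownian motion

Let $e$ range over the four unit lattice vectors. For a large constant $A$ and $u\in\mathbb R^2$, put $\langle u\rangle=(A^2+|u|^2)^{1/2}$ and
$$\Theta(u)=\tfrac1\pi\log(A+\langle u\rangle),\qquad\nu=\tfrac12\Delta\Theta=\frac{A}{2\pi\langle u\rangle^3},$$
$$w(u)=\sum_e\big(\Theta(u+e)-\Theta(u)\big),\qquad q_e(u)=\frac{\nu(u-e)}{w(u)}.$$
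The function $\nu$ is a probability density. Taylor's formula gives $w=2\nu+O(\langle u\rangle^{-4})$ and $\nabla w=2\nabla\nu+O(\langle u\rangle^{-5})$, uniformly in $A$. Fix $A$ so large that $1/4\le q_e\le1$. As $u\to\infty$,
$$q_e(u)=\frac{\nu(u)}{w(u)}\Big(1+\frac{3e\cdot u}{|u|^2}+O(|u|^{-2})\Big),\qquad\frac\nu w\to\frac12,\qquad|\nabla q_e|=O(|u|^{-2}).\tag{11}$$

View $\Pi$ as a rate-$4$ process in time, with uniform labels $(e,v)$, $v\in[0,1]$. A *tracker* is a piecewise constant path $\mathcal S$ with the following rule. At a point of $\Pi$ labeled $(e,v)$, it jumps by $e$ if $v\le q_e(\Upsilon)$, where $\Upsilon=Z-\mathcal S$ is its current error. A tracker lives on a translate of $\mathbb Z^2$.

An *excursion* is any tracker on an interval $[a,b]$ with $|\Upsilon_a|\le R_0+1$ and $|\Upsilon|>R_0$ on $(a,b)$. We allow $a=b$.

**Lemma 15.** *For a suitable constant $R_0$ the following hold.*

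(a) *There is a two-sided tracker with stationary error. Its lattice translate is uniform and independent of $(Z,\Pi)$. The law of its step sequence is equivalent to that of simple random walk.*

(b) *With probability $1-O(N^{-c})$, all excursions meeting $[-N,N]$, on all lattice translates, have height $O(N^{0.45})$ and duration $O(N^{0.95})$.*

(c) *There is a stationary ergodic set of integers $k$, of positive density, with the following property. All trackers on the lattice in (a) that have had $|\Upsilon|\le R_0$ by time $k$ agree after time $k+1$.*

*Proof.* (a) By construction, $\frac12\Delta w=\sum_e\nu(\cdot-e)-4\nu$. Equivalently,
$$\Big(\sum_eq_e-\tfrac12\Delta\Big)\frac w4=\nu.$$
By Feynman–Kac, if $\Upsilon$ starts with density $\nu$, its occupation density before the first jump is $w/4$. So the joint density of the first step $e$ and the new error $u$ is
$$\tfrac14w(u+e)q_e(u+e)=\tfrac14\nu(u).$$
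Thus the steps are i.i.d. uniform and the errors after jumps are stationary.

The time-stationary process is obtained by biasing with one holding time, which gives an equivalent law for the steps. Modulo $\mathbb Z^2$, its error is a stationary Brownian motion on the torus. This proves the claim about the translate.

(b) Let $\mathcal G$ be the generator of $\Upsilon$, and let $f(u)=|u|^{5/2}$. By (11),
$$\mathcal Gf=\Delta f-\frac{3u\cdot\nabla f}{|u|^2}+o(f/|u|^2)=\big(-\tfrac54+o(1)\big)\frac f{|u|^2}.$$

To treat all starting points together, consider a branching version of the error process. At each point of $\Pi$, a particle at $u$ takes every decision taken by some error within $\varepsilon$ of $u$. Every tracker starting within $\varepsilon$ of the initial particle is then shadowed by a particle.

By (11), branching changes the mean generator applied to $f$ by $O(\varepsilon f/|u|^2)$. Fix $\varepsilon$ small and $R_0$ large, so that the result is at most $-f/|u|^2$ for $|u|\ge R_0-1$. Kill particles below that radius.

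By optional stopping, some descendant of $u$ reaches radius $r$ with probability at most $f(u)r^{-5/2}$. Some descendant survives below radius $r$ for time $t$ with probability at most $f(u)e^{-t/r^2}$.

With superpolynomially high probability, every excursion starting in $[-N,N]$ has error at most $N^{0.01}$ up to the next integer time. Start particles at all such times from an $\varepsilon$-net of $B(0,N^{0.01})$. With $r=N^{0.45}$ and $t=N^{0.95}$, a union bound gives failure probability $O(N^{-0.08})$. Summing over $N,2N,4N,\dots$ handles earlier starting times.

(c) By (b), for large $r$ the following past-measurable event has positive probability: all trackers that have had error at most $R_0$ have error at most $r$ at time $k$. On one lattice this leaves finitely many states.

The function $q_e$ is nonconstant and has a limit at infinity. So for each $z\ne0$ there is $u$ with $q_e(u)>q_e(u+z)$. Hence, with positive probability, $Z$ and $\Pi$ make one of two given distinct trackers jump by $e$ while the other stays put. Repeating this merges any finite set of states within unit time, with positive probability.

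The driving noise together with Brownian motion on the torus is ergodic, which proves (c). ∎

Build the map from the stationary tracker. Assign each point of $\mathbb C$ to the vertex at the time of its first visit by $\eta$.

### Verification of (H1)

The potential zone of an excursion on $[a,b]$ is
$$\eta([a,b])\ \cup\ \eta\{s:\ \min(d_L(s,b),d_R(s,b))\le4(1+|\Upsilon_b|)\}.$$
Every time $b$ ends an excursion of the stationary tracker. The corresponding set is the *zone of $b$*.

Suppose $d_{\mathcal L}(s,t)\le1$, and let $u$ minimize $L$ on $[s,t]$. Then
$$d_L(s,t)\le1+|\Upsilon_s|+|\Upsilon_t|+2|\Upsilon_u|.$$
So the tree path from $s$ to $t$ lies in the zone of $s$, $t$ or $u$. The same holds for $\mathcal R$. Hence points at graph distance at most one are linked by three zones.

**Size of zones.** Put $N=n^{1.01}$ and $r=CN^{0.45}$, and cut time into blocks of length $r^2$. Whenever $L$ attains a running minimum, it has probability bounded below of falling by a further $r$ within time $r^2$. Hence the following holds with superpolynomially high probability, for every block endpoint in $[-2N,2N]$. The running minima from that endpoint during a descent of $r\log^2n$ meet at most $\log^5n$ blocks. Also, $L$ oscillates by at most $r\log n$ on each block in this window.

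Consequently, every ancestral tree segment of length $r$ starting in the window is covered by $O(\log^5n)$ blocks. The same holds for $R$.

By Pitman's theorem, $d_L(0,\cdot)$ and $d_R(0,\cdot)$ are three-dimensional Bessel processes in each time direction. With polynomially high probability they equal $|v|^{1/2+o(1)}$ for all $|v|\ge n$. Together with Lemma 15(b), this has two consequences when all visits to $\mathbb D$ occur in $[-n^{1.005},n^{1.005}]$:

- a potential zone meeting $\mathbb D$ only involves times in $[-N,N]$;
- any two of its points are joined inside it by a continuum covered by $O(\log^5n)$ segments of duration at most $n^{0.97}$.

By (F5), such zones meeting a fixed compact subset of $\mathbb D$ have diameter at most $n^{-c}$, with polynomially high probability. In particular $\mathbf P[\Omega_T]\to1$.

For the bound on Def, take $B=B(1/2,1/4)$ in the cone. For suitable constants $M,M'$, the following event has positive probability: $W_B,|t_B|\le M$, all bounded excursions of $\eta$ outside $\overline{\mathbb D}$ stay in $B(0,M)$, and $\mu(B(0,M)\setminus B)\le M'$. By (F4) this event belongs to $\mathcal F_B$.

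On it, the condition on visits to $\mathbb D$ can fail only if $\mu(B)>n^{0.005}-M'$, which has polynomially small probability. The second inequality of Lemma 1 uses only the Markov property, and so gives $\mathbf P_T[\mathrm{Def}]\le Ce^{-cT}$.

**Connectivity.** Suppose the zones near $I$ are small as in (Z). Let $G_I$ be the subgraph induced by the vertices at times in $\eta^{-1}(2I)$. We claim that all times in $\eta^{-1}(I)$ belong to one component of $G_I$.

Suppose $s<t$, $\eta(s)\in I$ and $d_R(s,t)=0$. Consider the times $u\in[s,t]$ with $\mathcal R_u\le\max(\mathcal R_s,\mathcal R_t)$. They satisfy
$$d_R(u,s)=R_u-R_s\le|\Upsilon_u|+\max(|\Upsilon_s|,|\Upsilon_t|).$$
So $\eta(u)$ shares a zone with $\eta(s)$, and lies in $2I$. The vertices at these times form a connected subgraph, since each excursion of $\mathcal R$ above that height is bridged by an edge. The case $d_L(s,t)=0$ is the same, with excursions returning to the same vertex.

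Thus the component of a time $t\in\eta^{-1}(I)$ depends only on $\eta(t)$. It is also locally constant in $t$. As $I$ is connected and $\eta^{-1}(I)$ is compact, the claim follows.

Each vertex of $G_I$ is reached by a jump located in $3I$. So (H1b) holds with $Y_I=1+\Pi(3I)$.

### Verification of (H2)

We may take $\zeta$ small. Then the connectivity claim applies, with high probability, to all squares $I$ of side comparable to $e^{-\zeta T}$.

By (F3) and (F5), $\eta^{-1}(2I)$ is covered by $n^{o(1)}$ intervals of length at most $n^{1-c}$. By (F7) and a union bound, the vertices of each such interval have diameter at most $n^{(1-c)/d_\gamma+o(1)}$. Connectivity gives the same bound for $I$. This is $o(n^{1/d_\gamma})$, as required.

### Verification of (H3)

Take $V\Subset V_1\Subset V_2\Subset\operatorname{int}F$, and define strands as before. In each continuum tree, consider the components of the preimage of $F$ that reach $\overline V_1$. There are finitely many. Each has a root, through which its branches leave toward infinity.

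By (F4) and (F6), these components, their lengths and their contour orders are locally determined. The phases are the heights of their roots relative to the tracker's lattice. They determine that lattice relative to $Z$ along every strand.

**Reconstructing the walk.** On each strand, start a tracker at the nearest lattice point. Let $\mathcal C_T$ be the following event. Every tracker on that lattice whose error is at most $R_0$ at some time of the strand before its first visit to $V_2$ has merged with this one before the strand visits $\overline V_1$.

The time between these two visits is of order $n$. So $\mathbf P[\mathcal C_T]\to1$ by Lemma 15(c). If zones are small, the stationary tracker has error at most $R_0$ somewhere between $\partial F$ and $V_2$. On $\mathcal C_T$, its error is therefore determined at all times over $V_1$.

**Reconstructing the gluing.** We must decide whether $d_{\mathcal L}(s,t)=0$, for $s<t$ over a small neighborhood of $\overline V$. If it is, then $\mathcal L_s=\mathcal L_t$ and the continuum tree path between them is small. Both conditions can be checked within one tree component. Given them, it remains to detect a time $u\in[s,t]$ with $\mathcal L_u<\mathcal L_s$.

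Let $u_0$ minimize $L$ on $[s,t]$; it lies on that tree path. If $u_0$ is not such a time but $u$ is, then
$$d_L(u,u_0)=L_u-L_{u_0}\le|\Upsilon_u|+|\Upsilon_{u_0}|.$$
So the tree path from $u$ to $u_0$ lies in a zone. In either case there is a witness over $V_1$ in the same component, and the contour order tells us whether it lies in $[s,t]$.

The same argument applies to $\mathcal R$. These relations determine the vertices and edges near $V$. This proves condition 1 of Lemma 14.

**Perturbing the phases.** Fix a small $\varepsilon$. Trim both trees to the points whose descendants have Euclidean diameter at least $\varepsilon$. Near $F$, the result is a finite, locally determined forest. It contains the parts near $F$ of all rays from the roots, including roots in a second, separated region.

On the first edge beyond root $i$, choose a nearby point outside $F$. Choose a disk $O_i$ around it that meets the trimmed trees only in this edge. Let $m_i$ be the length of the edge in $O_i$.

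Measure heights from a common ancestor of all these edges in each tree. The phases of the two ancestors are uniform and independent of the configuration, by Lemma 15(a). The length $m_j$ contributes to the height of root $i$ exactly when root $j$ lies on the ray from root $i$. This relation is a partial order, so the matrix is unitriangular. This proves condition 2, and hence (H3).

## 10. Proofs of Theorems A and B

**From local to global.** Theorem C and local absolute continuity give $d_T^V\to\kappa D^V$ in probability, for all $V$ in a countable open cover, with one constant $\kappa$ for each model. For Liouville graph distance, the cover is of $\mathbb C$. For the maps it is of $\mathbb D\setminus\{0\}$, and scale invariance of the cone [DMS] extends it to $\mathbb C\setminus\{0\}$.

Pass to a subsequence along which these limits hold a.s. For each compact subset of the covered region there is $\varepsilon>0$ such that
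$$d_T\wedge\varepsilon-(\kappa D)\wedge\varepsilon\to0$$
uniformly over pairs with one point in that set. Cut geodesics of either metric into boundedly many pieces shorter than $\varepsilon$. Since $D$ is proper, this gives locally uniform convergence, provided small neighborhoods of the cone's origin have small $d_T$-diameter.

For that last point, use stationarity. The diameter of the vertices visited during $[-\varepsilon n,\varepsilon n]$, where $n=e^{\gamma T}$, has the same law as for $[n-\varepsilon n,n+\varepsilon n]$. The latter is small by local convergence near $\eta(n)\ne0$. The former segment contains a neighborhood of $0$ that does not depend on $T$.

**Theorem A.** We have $e^{-\xi T}=n^{-1/d_\gamma}$. The rescaled counting measures converge to $\mu$ for the mated-CRT map. For the tracker map they converge to a constant multiple of $\mu$, by the ergodic theorem applied to the up-steps of $\mathcal L$. Scale invariance of the cone absorbs this constant into $\kappa$. Together with the convergence of distances and properness, this gives local Gromov–Hausdorff–Prokhorov convergence.

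By Lemma 15(a), the UITM is obtained from the tracker map by reweighting with a fixed integrable density. The distance between the rescaled map and the surface encoded by $n^{-1/2}Z_{n\cdot}$ still tends to zero in probability after reweighting. That rescaled Brownian motion is asymptotically independent of the density, because Brownian scaling is mixing. So the limit law is unchanged. ∎

**Theorem B.** The whole-plane statement has been proved. Let $\mathsf R$ be the interior of the rectangle in [DD], centered at $0$. For $u,v\in\mathsf R$, the cutting argument bounds every limit point of $\delta^{1/d_\gamma}$ times their distance between
$$\kappa\lim_{s\downarrow1}D(u,v;s\mathsf R)\quad\text{and}\quad\kappa D(u,v;\mathsf R).$$

These bounds agree a.s. Indeed, for a whole-plane GFF and rational $u,v$, the monotone function $s\mapsto D(u,v;s\mathsf R)$ has only countably many jumps. By scaling, the probability that some interior pair has a jump at $s$ does not depend on $s$, so it is zero. Absolute continuity transfers this to the Dirichlet field.

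Thus we have convergence for interior pairs. By [DD, Theorem 1.1], the distances divided by $Q_\delta$ are tight, with continuous limits that are true metrics. Hence $Q_\delta\asymp\delta^{-1/d_\gamma}$, and the convergence is uniform on the closed rectangle.

Finally, Weyl scaling and Cameron–Martin show that the limiting crossing distance has full support in $(0,\infty)$. Its median is therefore unique, and $\delta^{1/d_\gamma}Q_\delta$ converges to it. ∎
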